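# Toric degenerations of Richardson varieties and cluster varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Richardson variety, in every symmetrizable Kac–Moody type, degenerates to an irreducible normal toric variety. So does every projected Richardson variety of finite type, and in particular every positroid variety. The polytopes extend the string polytopes of Schubert varieties. These results follow from a general theorem on log Calabi–Yau varieties with a torus chart. That theorem also gives toric degenerations of every polarized minimal model of a cluster $\mathcal X$-variety or of a full rank cluster $\mathcal A$-variety, with no hypothesis on canonical bases. It implies that every finitely generated upper cluster algebra of full rank is Gorenstein with canonical singularities.

## 1. Introduction

### 1.1. Previous results

By a *toric degeneration* of a polarized variety $(X,L)$ we mean a flat, finitely generated, graded $\mathbb C[t]$-algebra whose fibres at $t\ne0$ are the section ring of $L$ and whose fibre at $t=0$ is a normal affine semigroup ring. Its Proj degenerates $X$ to an irreducible normal toric variety.

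Caldero [Ca] constructed toric degenerations of Schubert varieties from the string cones of Littelmann and Berenstein–Zelevinsky [Lt, BZ]. Morier-Genoud [MG] took up the same problem for Richardson varieties. She obtained *semitoric* degenerations, whose limits are unions of toric varieties. Fujita [Ft] extended this to cluster charts of the flag variety, again with reducible limits in general. Irreducible limits are known for special families in type $A$ [MG, BCM]. For recent work on positroid varieties see [CEH].

For compactified cluster varieties, toric degenerations have been constructed from theta bases [GHKK, FO, BCMN]. The valuative independence and reciprocity theorems of [CMMM] strengthen this method considerably. Together with the cluster structures of [CGGLSS, GLS], they may offer another route to Richardson varieties of finite type. The method needs theta functions to span the relevant spaces, which is a form of the Fock–Goncharov conjecture, and that conjecture fails in general [GHK]. Moraga [Mo, Problem 9.9] asks for toric degenerations of all cluster type pairs.

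### 1.2. Richardson varieties

Let $G$ be a simply connected semisimple group, or a symmetrizable Kac–Moody group, over $\mathbb C$. Let $B=HU$ and $B^-=HU^-$ be opposite Borel subgroups, and $\varpi_1,\dots,\varpi_r$ the fundamental weights. In the $i$-th root $SL_2$ put
$$x_i(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad y_i(a)=\begin{pmatrix}1&0\\a&1\end{pmatrix},\qquad \dot s_i=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
For $v\le w$ in the Weyl group, the Richardson variety is $X_w^v=\overline{BwB/B}\cap\overline{B^-vB/B}$.

Fix a reduced word $w=s_{i_1}\cdots s_{i_\ell}$. Put $v_\ell=v$ and $v_{k-1}=\min(v_k,v_ks_{i_k})$, so that $v_0=e$. Let $J=\{k:v_k=v_{k-1}\}$. The Marsh–Rietsch parametrization [MR] is
$$p(z)=g_1\cdots g_\ell,\qquad g_k=\begin{cases}y_{i_k}(z_k)&k\in J,\\ \dot s_{i_k}&k\notin J,\end{cases}\qquad z\in(\mathbb C^*)^J.$$
Let $\lambda=\sum\lambda_i\varpi_i$ be dominant. View a nonzero section $\phi\in H^0(X_w^v,L_\lambda)$ as a $B$-semi-invariant function on the preimage of $X_w^v$ in $G$. Let $\operatorname{lead}\phi\in\mathbb Z^J$ be the lexicographically largest exponent of $\phi(p(z))$.

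**Theorem A.** *Let $v\le w$ and the reduced word be arbitrary.*

1. *The pairs $(\operatorname{lead}\phi,\lambda)$ are exactly the lattice points of a rational polyhedral convex cone $\sigma\subset\mathbb R^J\times\mathbb R^r$.*
2. *For regular dominant $\lambda$, the pair $(X_w^v,L_\lambda)$ has a toric degeneration with polytope $\Delta(\lambda)=\{m:(m,\lambda)\in\sigma\}$.*
3. *In this degeneration every Richardson subvariety of $X_w^v$ degenerates to a reduced union of torus orbit closures.*
4. *If $G$ is semisimple, every projected Richardson variety in $G/P$ has a toric degeneration for every ample line bundle on $G/P$. This includes all positroid varieties.*

For $v=e$, the $\Delta(\lambda)$ are the string polytopes [Kv, FO]. Thus (2) extends Caldero's theorem to all $v$, and Morier-Genoud's theorem corresponds to the case $X_w^v=G/B$ of (3).

### 1.3. The general theorem

Let $M$ be a lattice of rank $d\geq1$ with dual $N$. Let $T$ be the torus with character lattice $M$, and put $\Omega=d\log z_1\wedge\dots\wedge d\log z_d$. For $u\in N$ define the monomial valuation
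$$\nu_u\Big(\sum c_mz^m\Big)=\min\{\langle m,u\rangle:c_m\neq0\}.$$
We use a standard fact about toric pairs: $\Omega$ has at most a simple pole along any divisorial valuation, and the valuations along which it has a pole are the $\nu_u$ with $u$ primitive.

A *model* over a field $k\supseteq\mathbb C$ is a normal $k$-variety $Y$ with function field $k(T)$ on which $\Omega$ vanishes along no divisor. Then $D=-\operatorname{div}\Omega$ is reduced and $(Y,D)$ is log canonical (lc). The *strata* of $Y$ are the components of $D$ and, recursively, the components of intersections of two strata.

For a prime divisor $E\not\subset D$, define $n_E\in N$ by $\langle m,n_E\rangle=\operatorname{ord}_Ez^m$. Call $E$ an *exchange divisor* if $n_E\ne0$. There are finitely many of these. An *exchange polynomial* for $E$ is a Laurent polynomial
$$P_E=1+\sum_{m\in A_E}c_{E,m}z^m,\qquad A_E\subset (M\cap n_E^\perp)\setminus\{0\},$$
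that vanishes on $E$. A choice of one $P_E$ for each exchange divisor is *skew* if there are numbers $\delta_{E,m}>0$ such that
$$\delta_{E,m}\langle m,n_{E'}\rangle+\delta_{E',m'}\langle m',n_E\rangle\ge0\qquad\text{for all }E,E',\ m\in A_E,\ m'\in A_{E'}.\tag{S}$$
In our applications equality holds. A vector $\xi\in N$ is *positive* if $\langle m,\xi\rangle>0$ for all $E$ and all $m\in A_E$.

Write $\operatorname{in}_\xi f$ for the part of a Laurent polynomial $f$ of lowest $\xi$-weight. For a subspace $V$, write $\operatorname{in}_\xi V$ for the span of the $\operatorname{in}_\xi f$ with $f\in V$.

If $X$ is a projective model, the map $T\dashrightarrow X$ is defined outside codimension two, and every line bundle pulls back to a trivial one there. A choice of trivialization turns sections into Laurent polynomials.

**Theorem B.** *Let $X$ be a projective model over $\mathbb C$ with skew exchange polynomials and a positive vector $\xi$. Let $L_1,\dots,L_r$ be semiample line bundles with ample tensor product, trivialized as above. Put $L_\lambda=\bigotimes L_i^{\lambda_i}$ for $\lambda\in\mathbb N^r$.*

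*There is a rational polyhedral convex cone $\sigma\subset M_{\mathbb R}\times\mathbb R^r_{\ge0}$, independent of $\xi$, such that*
$$\operatorname{in}_\xi H^0(X,L_\lambda)=\operatorname{span}\{z^m:(m,\lambda)\in\sigma\}\qquad\text{for all }\lambda\in\mathbb N^r.$$
*In particular, $(X,L)$ has a toric degeneration for every ample $L$. In it, every stratum degenerates to a reduced union of orbit closures.*

We do not assume that $X$ is of Fano type, that $X\setminus D$ is affine, or that $\mathcal O(X\setminus D)$ is finitely generated.

**Theorem C.** *All cluster data below are skew-symmetrizable.*

1. *Let $\mathcal V$ be a cluster $\mathcal X$-variety, or a cluster $\mathcal A$-variety whose extended exchange matrix has full rank. Let $X$ be a normal projective variety birational to $\mathcal V$, each prime divisor of which is a divisor of $\mathcal V$ or a pole of $\Omega$. Then every seed gives a toric degeneration of $(X,L)$, for every ample $L$.*
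2. *Let $\mathcal U$ be an upper cluster algebra over $\mathbb C$ of geometric type and full rank, with any set of frozen variables inverted. If $\mathcal U$ is finitely generated, then it is Gorenstein with canonical singularities. For every seed and positive $\xi$, the algebra $\operatorname{in}_\xi\mathcal U$ is a normal affine semigroup ring. It is the whole Laurent ring if all frozen variables are inverted.*

The proof of Theorem B has two parts. The minimal model program produces a degeneration with irreducible special fibre. That fibre can fail to be normal and toric only where exchange divisors meet it away from the boundary. Local intersection numbers on a normal surface are symmetric, while (S) is a skew-symmetry condition, and this rules out such meetings.

## 2. Finite generation

We use the following results over $\mathbb C$.

**(I)** [HX, Theorem 1.1]. Let $W\to Z$ be a projective morphism of normal varieties and $(W,\Delta)$ a dlt pair with rational boundary. Suppose the pair has a good minimal model over an open set $Z^\circ\subset Z$, and every stratum of $\lfloor\Delta\rfloor$ meets the preimage of $Z^\circ$. Then it has a good minimal model over $Z$. Hence its relative log canonical algebra is finitely generated.

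**(II)** [Al], [Ko, Theorem 7.20]. If $(Y,D)$ is lc and a point $y$, not necessarily closed, is not the generic point of an lc centre, then $\operatorname{depth}\mathcal O_{Y,y}\ge\min(3,\dim\mathcal O_{Y,y})$.

**(III)** (Ambro, Fujino; see [Fn, Theorem 9.1].) An intersection of lc centres of an lc pair is a union of lc centres. Every union of lc centres is seminormal. Consequently the scheme-theoretic intersection of two lc centres is reduced.

**(IV)** [Mu, II(b)]. On a normal surface germ $(S,s)$, distinct irreducible curve germs have intersection numbers $C\cdot C'=C'\cdot C>0$. If $f$ is meromorphic and $\operatorname{ord}_Cf=0$, its order on the normalization of $C$ is
$$\operatorname{ord}_s(f|_C)=\sum_{C'\ne C}\operatorname{ord}_{C'}(f)\,(C\cdot C').$$

The next lemma is a variant of the finite generation argument for lc places used in K-stability. See [Liu, §2] and its references for the Fano type case.

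**Lemma 2.1.** *Let $Z$ be a normal affine variety, $t\neq0$ a regular function, and $Z^\circ=\{t\ne0\}$. Let $\Theta$ be a rational top form with at most a simple pole along every divisor over $Z$, and with no divisor of zeros on $Z^\circ$. Let $G_1,\dots,G_s$ be divisors over $Z$ with $\operatorname{ord}_{G_j}\Theta=-1$ and $\operatorname{ord}_{G_j}t=1$. Then*
$$\{f\in\mathcal O(Z^\circ):\operatorname{ord}_{G_j}f\ge0\text{ for all }j\}$$
*is a finitely generated $\mathbb C$-algebra.*

*Proof.* Choose a projective resolution $\pi:W\to Z$ on which the $G_j$ appear. Put $W_0=\operatorname{div}_W(t)$ and $G=\sum G_j$. Let $\Gamma$ be the reduced union of $W_0$, the exceptional divisors and the poles of $\Theta$. We may assume that $\Gamma$ has simple normal crossings.

For small rational $\epsilon>0$ put $\Delta=\Gamma-\epsilon(W_0+G)$. The pair $(W,\Delta)$ is dlt. No component of $\lfloor\Delta\rfloor$ lies in $W_0$, so by normal crossings no stratum of it does.

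Over $Z^\circ$, the divisor $K_W+\Delta$ is linearly equivalent to $\operatorname{div}\Theta+\Gamma$, which is effective and exceptional there. So the pair has a good minimal model over $Z^\circ$, namely a dlt modification of $(Z^\circ,-\operatorname{div}\Theta)$ [Ko, Theorem 1.34]. By (I), the section ring of
$$Q=\operatorname{div}\Theta+\Gamma+\epsilon(W_0-G)\ \sim_{\mathbb Q}\ K_W+\Delta$$
is finitely generated, after passing to a multiple of $Q$.

The divisor $Q$ is effective. Its support consists of all components of $W_0$ other than the $G_j$, together with some exceptional divisors not in $W_0$. Hence $\bigcup_kH^0(W,kQ)$ is the algebra in the statement. This union is a quotient of the section ring. ∎

## 3. The special fibre is toric

Put $K=\mathbb C(t)$ and $\mathcal O=\mathbb C[t]_{(t)}$.

**Theorem 3.1.** *Let $Y=\operatorname{Spec}R$ be an affine model over $K$ with $R\subset K[M]$. Suppose it has skew exchange polynomials with all $c_{E,m}\in t\mathcal O$. Put $\mathcal R=R\cap\mathcal O[M]$.*

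1. *The $\mathcal O$-algebra $\mathcal R$ is finitely generated.*
2. *We have $\mathcal R/t\mathcal R=\mathbb C[\sigma\cap M]$ for a full-dimensional rational polyhedral convex cone $\sigma$. If $D=0$, then $\sigma=M_{\mathbb R}$.*
3. *If $I\subset R$ is the ideal of a stratum, the image of $I\cap\mathcal R$ in $\mathcal R/t\mathcal R$ is a radical monomial ideal.*

*Proof.* **Step 1: the total space.** Put $\Theta=d\log t\wedge\Omega$. Choose generators of $R$ lying in $\mathbb C[t][M]$. Let $Z\to\mathbb A^1$ be the normalization of the spectrum of the $\mathbb C[t]$-algebra they generate. Its generic fibre is $Y$. After removing finitely many fibres other than the one over $0$, we may assume that $\Theta$ has no zeros on $\{t\neq0\}$.

The $t$-adic valuation of $\mathcal O[M]$ has a centre on $Z$ and is a pole of $\Theta$. Applying Lemma 2.1 to it gives a normal affine variety $\mathcal Y$ over a neighbourhood of $0\in\mathbb A^1$. Its coordinate ring, tensored with $\mathcal O$ over $\mathbb C[t]$, is $\mathcal R$. This proves (1).

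The ring $R_0=\mathcal R/t\mathcal R$ embeds in $\mathbb C[M]$, so $\mathcal Y_0=\operatorname{Spec}R_0$ is a prime Cartier divisor. The local ring of $\mathcal Y$ at its generic point is a DVR dominated by the $t$-adic valuation ring, hence equal to it. Therefore $\mathcal Y_0$ has function field $\mathbb C(T)$, and the residue of $\Theta$ along it is $\Omega$.

Let $\mathcal D$ be the closure of $D$. Then $\operatorname{div}\Theta=-\mathcal D-\mathcal Y_0$, and $(\mathcal Y,\mathcal D+\mathcal Y_0)$ is lc. It follows that $(\mathcal Y,\mathcal D)$ has no lc centre inside $\mathcal Y_0$. By (II), $\mathcal Y_0$ satisfies Serre's condition $S_2$.

Fix a prime divisor $F$ of $\mathcal Y_0$. Cut $\mathcal Y$ by $d-1$ general affine hyperplanes. We get a normal surface $S$ through a general point $s$ of $F$. By Bertini's theorem, the finitely many divisors considered below restrict to $S$ with unchanged multiplicities, and the restricted pair is lc.

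**Step 2: if $F\subset\mathcal D$, then $\mathcal O_{\mathcal Y_0,F}$ is the valuation ring of a monomial valuation.**

The reduced boundary of an lc surface pair has only smooth points and nodes [KM, Theorem 4.15]. Both $\mathcal Y_0|_S$ and $\mathcal D|_S$ pass through $s$, so $\mathcal Y_0|_S$ is smooth at $s$. This curve is cut out of $\mathcal Y$ by $t$ and the $d-1$ hyperplanes. Hence $\mathcal Y$ and $\mathcal Y_0$ are smooth at $s$.

Near $s$, the residue $\Omega$ has divisor $-\mathcal D|_{\mathcal Y_0}$, so it has a pole along $F$. Thus $\operatorname{ord}_F=\nu_{u_F}$ for some $u_F\in N$.

**Step 3: if $F\not\subset\mathcal D$, then $F$ lies in the closure of no exchange divisor.**

Suppose otherwise. Let $\mathcal C$ be the set of analytic branches at $s$ of the curves $\overline E\cap S$, where $E$ runs over the exchange divisors. This set is finite and nonempty. For a branch $C$ of $\overline E\cap S$, put $n_C=n_E$.

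Monomials have order zero along $\mathcal Y_0$, and $s\notin\mathcal D$. So on the germ $(S,s)$ we have
$$\operatorname{div}(z^m)=\sum_{C\in\mathcal C}\langle m,n_C\rangle\,C\qquad(m\in M).$$

On a branch $C$ of $\overline E\cap S$, the relation
$$1+\sum_{m\in A_E}c_{E,m}\,z^m|_C=0$$
holds, and every $c_{E,m}$ vanishes at $s$. Hence there is some $m_C\in A_E$ for which $z^{m_C}|_C$ has a pole at $s$. Put $\delta_C=\delta_{E,m_C}$. By (IV) and (S),
$$0>\sum_{C\in\mathcal C}\delta_C\operatorname{ord}_s(z^{m_C}|_C)
=\sum_{\{C,C'\}}\big(\delta_C\langle m_C,n_{C'}\rangle+\delta_{C'}\langle m_{C'},n_C\rangle\big)(C\cdot C')\ge0,$$
where the second sum runs over unordered pairs of distinct branches. This is a contradiction.

**Step 4: proof of (2).** If $F\not\subset\mathcal D$, Step 3 shows that no monomial has a zero or pole through the generic point of $F$. Since $\mathcal Y$ is normal, every monomial is a unit there. Thus
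$$R_0\subset\mathbb C[M]\subset\mathcal O_{\mathcal Y_0,F}.$$
So $\mathcal O_{\mathcal Y_0,F}$ is a localization of $\mathbb C[M]$, and is regular.

Together with Step 2, this shows that $\mathcal Y_0$ is regular in codimension one. It is also $S_2$, hence normal. Therefore
$$R_0=\bigcap_F\mathcal O_{\mathcal Y_0,F}=\{f\in\mathbb C[M]:\nu_{u_F}(f)\ge0\text{ for all }F\subset\mathcal D\}.$$
Only finitely many $F$ lie in $\mathcal D$. So (2) holds with $\sigma=\{m:\langle m,u_F\rangle\ge0\text{ for all }F\subset\mathcal D\}$. This cone is full-dimensional because $\operatorname{Frac}R_0=\mathbb C(T)$.

**Step 5: proof of (3).** By (III), the closure $\mathcal Z$ of a stratum is an lc centre of $(\mathcal Y,\mathcal D+\mathcal Y_0)$. By (III) again, the scheme $\mathcal Z\cap\mathcal Y_0$ is a reduced union of lc centres. It remains to show that any lc centre $Z'\subset\mathcal Y_0$ is an orbit closure.

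Let $O$ be the orbit containing the generic point of $Z'$. If $Z'\ne\overline O$, choose $h\in\mathcal O(\mathcal Y)$ vanishing on $Z'$ but not on $O$. The different of $\mathcal D$ on $\mathcal Y_0$ is the toric boundary $-\operatorname{div}\Omega$. Near the generic point of $Z'$, the divisor of $h$ contains no lc centre of this toric pair. So adding $\epsilon\operatorname{div}h$ keeps it lc there for small $\epsilon>0$.

By inversion of adjunction [Kw], $(\mathcal Y,\mathcal D+\mathcal Y_0+\epsilon\operatorname{div}h)$ is lc at that point. This is impossible, since $h$ vanishes on the lc centre $Z'$. ∎

**Corollary 3.2.** *Let $\operatorname{Spec}R$, with $R\subset\mathbb C[M]$, be an affine model over $\mathbb C$ with skew exchange polynomials and a positive vector $\xi$. Then $\operatorname{in}_\xi R=\mathbb C[\sigma\cap M]$, with $\sigma$ as in Theorem 3.1(2). If $I$ is the ideal of a stratum, then $\operatorname{in}_\xi I$ is a radical monomial ideal.*

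*Proof.* The automorphism $\psi:z^m\mapsto t^{\langle m,\xi\rangle}z^m$ of $K[M]$ preserves $\Omega$ over $K$ and the vectors $n_E$. It multiplies $c_{E,m}$ by a positive power of $t$. So Theorem 3.1 applies to $\psi(R\otimes K)$.

For any subspace $V\subset\mathbb C[M]$, the reduction of $\psi(V\otimes K)\cap\mathcal O[M]$ modulo $t$ is $\operatorname{in}_\xi V$. To see this, reduce to finite-dimensional $V$ and take a basis with linearly independent initial forms. ∎

The Rees algebra
$$\operatorname{Rees}_\xi R=\bigoplus_{a\in\mathbb Z}t^{-a}\{f\in R:\nu_\xi(f)\ge a\}$$
is flat over $\mathbb C[t]$. Its fibre is $R$ at $t\ne0$ and $\operatorname{in}_\xi R$ at $t=0$. Suppose $R$ is graded by a quotient of $M$, with finite-dimensional pieces. Then lifts of homogeneous generators of $\operatorname{in}_\xi R$ generate the Rees algebra over $\mathbb C[t]$, because the filtration on each piece is finite.

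## 4. Proofs of Theorems B and C

### Proof of Theorem B

Put $R=\bigoplus_\lambda H^0(X,L_\lambda)$, $Y=\operatorname{Spec}R$ and $V=\operatorname{Spec}_X\bigoplus_\lambda L_\lambda$, with projection $\pi:V\to X$. Since the $L_i$ are semiample, $R$ is finitely generated and normal, and $V\to Y$ is proper with connected fibres.

Let $V_1,\dots,V_r$ be the coordinate hyperplane bundles in $V$, and $V^\circ$ their complement. A complete curve meeting $V^\circ$ would carry nonzero sections of all the $\pi^*L_i^{-1}$. This contradicts ampleness of $\bigotimes L_i$. So $V^\circ\to Y$ is an open immersion, and every prime divisor of $Y$ comes from one of $V$.

The trivializations are rational sections $e_i$ of $L_i$, and hence rational functions $y_i$ on $V$. They give an inclusion $R\subset\mathbb C[M\oplus\mathbb Z^r]$. On $V$ we have
$$\operatorname{div}(\Omega\wedge d\log y_1\wedge\dots\wedge d\log y_r)=-\pi^*D-\sum V_i.$$
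Thus $Y$ is a model for the lattice $M\oplus\mathbb Z^r$.

Consider a prime divisor $E\not\subset D$ of $X$ with $n_E=0$. It has a centre on $T$. Since $\Omega$ vanishes along every exceptional divisor over $T$, it is a divisor of $T$, so $\operatorname{ord}_Ee_i=0$. Therefore every exchange divisor of $Y$ comes from $\pi^{-1}(E)$ for an exchange divisor $E$ of $X$. The same $P_E$ serves for it. Condition (S) is unchanged, and $(\xi,0)$ is positive.

Corollary 3.2 now gives $\sigma$. If $L_\lambda$ is ample, the Rees algebra of $\bigoplus_kH^0(X,L_{k\lambda})$ is a toric degeneration. For a stratum $Z\subset X$, the closure of $\pi^{-1}(Z)\cap V^\circ$ is a stratum of $Y$. Its ideal consists of the sections vanishing on $Z$. This gives the assertion about strata.

Finally, we show independence of $\xi$. Decompose the Plücker vector of $H^0(X,L_\lambda)\subset\mathbb C[M]$ into nonzero $T$-weight components $p_\mu$. The Plücker vector of the initial space is the sum of those $p_\mu$ for which $\langle\mu,\xi\rangle$ is minimal. For every positive $\xi$ the initial space is $T$-stable, so the minimizing $\mu$ is unique. The positive vectors are the lattice points of an open convex cone. That cone therefore meets no wall of the rational normal fan of $\operatorname{conv}\{\mu\}$, so the minimizer is constant on it. ∎

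**Proposition 4.1.** *Under the hypotheses of Corollary 3.2, $\operatorname{Spec}R$ has rational singularities.*

*Proof.* Choose a basis $u_1,\dots,u_d$ of $N$, and put
$$\widetilde R=\{f\in R[y^{\pm1}]:\nu_{(\pm u_i,1)}(f)\ge0\text{ for all }i\text{ and both signs}\}.$$
Its degree $k$ part in $y$ consists of the elements of $R$ with exponents in $[-k,k]^d$. It is finitely generated by Lemma 2.1, applied with $t=y$. Here $Z$ is the normalization of $\operatorname{Spec}\mathbb C[y,y^af_1,\dots,y^af_s]$, where the $f_j$ generate $R$ and $a\gg0$.

By [Ma, Theorem 12.3], each prime divisor of $\operatorname{Spec}\widetilde R$ is a divisor of $\operatorname{Spec}R[y^{\pm1}]$ or one of the displayed monomial valuations. So Corollary 3.2 applies to $\widetilde R$, with the same exchange polynomials.

By Elkik's theorem [El], $\operatorname{Spec}\operatorname{Rees}_{(\xi,0)}\widetilde R$ has rational singularities along its toric fibre $t=0$. Its nonrational locus is closed and stable under the torus $(\mathbb C^*)^2$ defined by the two gradings. Every orbit closure meets $t=0$: first contract to the vertex using the $y$-grading, then scale $t$. So the nonrational locus is empty. This variety contains $\operatorname{Spec}R\times(\mathbb C^*)^2$ as an open subset. ∎

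### Proof of Theorem C

Mutations preserve $\Omega$ up to sign. In both cases of (1), every divisor of $\mathcal V$ appears in the chosen seed torus or in an adjacent one [GHK, §3].

In the $\mathcal A$ case, let $x_j$ be the cluster coordinates and $(b_{jk})$ the extended exchange matrix. An exchange divisor $E$ is a component of $\{x_k=0\}$ in the $k$-th adjacent torus. So $n_E$ is the $k$-th basis vector, and we take $P_E=1+z^{m_k}$ with $z^{m_k}=\prod_jx_j^{b_{jk}}$. Skew-symmetrizability gives (S). Full rank means that the $m_k$ are linearly independent, so a positive $\xi$ exists.

In the $\mathcal X$ case, the mutation is
$$X_k'=X_k^{-1},\qquad X_j'=X_j\big(1+X_k^{-\operatorname{sgn}\epsilon_{jk}}\big)^{-\epsilon_{jk}}\quad(j\neq k).$$
An exchange divisor is $E=\{1+X_k'=0\}$, and $\operatorname{ord}_EX_j=\epsilon_{jk}$. Take $P_E=1+X_k$. Again (S) follows from skew-symmetrizability, and $\xi=(1,\dots,1)$ is positive. Theorem B now proves (1).

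For (2), $\mathcal U$ is the intersection of the Laurent rings of a seed and its neighbours [BFZ, Corollary 1.9], subject to $\operatorname{ord}_{x_j}\ge0$ for the non-inverted frozen variables $x_j$. By [Ma, Theorem 12.3], each prime divisor of $\operatorname{Spec}\mathcal U$ is a divisor of one of these tori or one of these valuations. So $\operatorname{Spec}\mathcal U$ is a model with the exchange polynomials above, and $D$ is the divisor of the product of the non-inverted frozen variables.

Corollary 3.2 describes $\operatorname{in}_\xi\mathcal U$. By Proposition 4.1 the singularities are rational, hence Cohen–Macaulay. The canonical divisor $-D$ is principal, so they are Gorenstein and canonical [KM, Corollary 5.24]. ∎

## 5. Proof of Theorem A

We check the hypotheses of Theorem B directly, without using cluster structures. The two-form below is of the kind used by Mellit [Me]. The idea of reading exchange monomials from its residues along the boundary of the torus comes from [GLS].

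Put $X=X_w^v$, $X^\circ=(BwB/B)\cap(B^-vB/B)$ and $\partial X=X\setminus X^\circ$. We may assume $v<w$. For Kac–Moody groups and their cells we follow [Ku].

By [KS, Lemmas 4.3 and 4.4], $X$ is normal and irreducible, and $K_X+\partial X\sim0$. Its dimension is $\ell(w)-\ell(v)=|J|$. By [KS, Theorem 3.2], $\partial X$ is a limit of klt boundaries supported on it, so $(X,\partial X)$ is lc.

### 5.1. The torus

Put $w_k=s_{i_1}\cdots s_{i_k}$ and $\beta_k^\vee=w_{k-1}\alpha_{i_k}^\vee$. Define
$$c_k=x_{i_k}(a_k)\dot s_{i_k},\qquad q_k=c_1\cdots c_k\in U\dot w_k,\qquad p_k=g_1\cdots g_k\in U^-\dot v_k.$$
The map $(a_1,\dots,a_\ell)\mapsto q_\ell B$ identifies $\mathbb A^\ell$ with $BwB/B$. Let $T$ be the locally closed subset on which $q_kB\in B^-v_kB/B$ for all $k$.

The map $z\mapsto p_\ell B$ is a bijection from $(\mathbb C^*)^J$ to $T$, and $p_kB=q_kB$ on $T$ [MR, Proposition 5.2]. The inductive proof works in every type. Given $q_{k-1}B=p_{k-1}B$, the possible values of $q_kB$ are the points $p_{k-1}y_{i_k}(z)B$ with $z\ne0$, and the point $p_{k-1}\dot s_{i_k}B$. Since $v_{k-1}\alpha_{i_k}>0$, the former lie in the opposite cell of $v_{k-1}$ and the latter in that of $v_{k-1}s_{i_k}$.

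Write $p_k=q_kb_k$ with $b_k\in B$, and let $h_k$ be the image of $b_k$ in $H$. Then $b_{k-1}g_k=c_kb_k$. Compute this identity in the Levi quotient of the minimal parabolic of $i=i_k$, dropping the index $i$. Write $b_{k-1}=x(a)h$ there, with $h=h_{k-1}$. The identity $y(\zeta)=x(1/\zeta)\,\dot s\,x(\zeta)\,\alpha^\vee(\zeta)$ gives
$$\begin{aligned}
k\notin J:&\quad c_k=x(a)\dot s,&&b_k=s(h);\\
k\in J:&\quad c_k=x(a+1/\zeta)\dot s,&&b_k=x(\zeta)\alpha^\vee(\zeta)h,\qquad \zeta=z_k/\alpha(h).
\end{aligned}\tag{1}$$
In the second case $h_k=\alpha^\vee(z_k)s(h_{k-1})$. By induction,
$$w_k(h_k)=\prod_{j\in J,\ j\le k}\beta_j^\vee(z_j)^{-1}.\tag{2}$$

Let $\eta_\lambda$ be a highest weight vector of dominant weight $\lambda$. The coefficient of $\dot v_k\eta_\lambda$ in $q_k\eta_\lambda$ is a polynomial in the $a_j$. On $T$ it equals $\lambda(h_k)^{-1}$. For $k=\ell$ it vanishes nowhere on $X^\circ$. This has two consequences.

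- **(a)** For $k\in J$, the function $\varpi_{i_k}(h_k)^{-1}$ is regular on $X^\circ$. It equals $z_k^{-1}$ times a Laurent monomial in the $z_j$ with $j<k$.
- **(b)** The map $h_\ell$ extends to a morphism $X^\circ\to H$.

By (a), the $z_k$ are regular on $T$, so $T\cong(\mathbb C^*)^J$. Since $\dim T=\dim X$, the torus $T$ is open in $X$.

Let $\Omega'$ be a top form with divisor $-\partial X$. On $T$ it equals $cz^m\Omega$ for some $c$ and $m$. Because $(X,\partial X)$ is lc, $\Omega'$ has at most a simple pole along every $\nu_u$ with $u$ primitive. This forces $m=0$. Hence $X$ is a model, with $D=\partial X$.

### 5.2. A regular two-form

Normalize the invariant form on $\mathfrak g$ to be integral on coroots and positive on each simple coroot. Put $\kappa_{jk}=(\beta_j^\vee,\beta_k^\vee)$ for $j,k\in J$. Then $\kappa_{kk}>0$.

**Lemma 5.1.** *The form $\omega=\sum_{j<k}\kappa_{jk}\,d\log z_j\wedge d\log z_k$ is regular on $X^\circ$.*

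*Proof.* For $G$-valued maps put $\rho(g)=dg\,g^{-1}$, and define the two-form $(g|g')=(g^{-1}dg\wedge\rho(g'))$ using the invariant form. On $T$, our maps are finite products of maps to $H$ and to real root subgroups, so these expressions also make sense in the Kac–Moody case. Invariance of the form gives
$$(g|g')+(gg'|g'')=(g|g'g'')+(g'|g'').\tag{3}$$

Put $\omega_k=(q_k|b_k)$. The Lie algebras $\mathfrak u$ and $\mathfrak u^-$ are isotropic, and the roots $w_{k-1}\alpha_{i_k}$ and $v_{k-1}\alpha_{i_k}$ are positive. Hence $(q_{k-1}|c_k)=0$ and $(p_{k-1}|g_k)=0$. Applying (3) to $(q_{k-1},c_k,b_k)$ and to $(q_{k-1},b_{k-1},g_k)$ gives
$$\omega_k-\omega_{k-1}=(c_k|b_k)-(b_{k-1}|g_k).$$
The nilradical of a minimal parabolic algebra is orthogonal to that algebra. So we can compute the right side in the Levi quotient, using (1).

For $k\notin J$ both terms vanish. For $k\in J$, let $e,f$ be the Chevalley generators and put $\tau=d\log z_k$. Then $c_k^{-1}dc_k=-f\,d(a+1/\zeta)$, and the $e$-component of $\rho(b_k)$ is $-\zeta\tau$. Thus
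$$(c_k|b_k)=(e,f)\big(\zeta\,da+d\log\alpha(h)\big)\wedge\tau,\qquad (b_{k-1}|g_k)=(e,f)\,\zeta\,da\wedge\tau.$$
Their difference is $(d\log h_{k-1},\alpha^\vee)\wedge\tau$. Summing over $k$ and using (2) gives $\omega_\ell=-\omega$.

It remains to extend $\omega_\ell$. Drop the index $\ell$ from $p,q,b$. Since $\rho(p)=\rho(q)+\operatorname{Ad}_q\rho(b)$ and the invariant form is symmetric,
$$\omega_\ell=(\rho(q)\wedge\rho(p)).$$
The standard parametrization of the opposite cell gives a regular lift $p':X^\circ\to(U^-\cap\dot vU^-\dot v^{-1})\dot v$. On $T$ we have $p=p'u$ with $u\in U\cap\dot v^{-1}U^-\dot v$. Therefore $\rho(p)-\rho(p')$ takes values in $\mathfrak u^-\cap\operatorname{Ad}_p\mathfrak u$, while $\rho(q)$ takes values in $\mathfrak u^-+\operatorname{Ad}_p\mathfrak b$. These two spaces are orthogonal, so
$$\omega_\ell=(\rho(q)\wedge\rho(p')).$$
Both $q$ and $p'$ are regular on $X^\circ$. The form $\rho(q)$ takes values in the finite-dimensional space $\mathfrak u\cap\operatorname{Ad}_{\dot w}\mathfrak u^-$, so only finitely many root components of $\rho(p')$ occur. Hence $\omega_\ell$ is regular on $X^\circ$. ∎

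### 5.3. Exchange polynomials

Let $E$ be an exchange divisor, and write $n=n_E=(\operatorname{ord}_Ez_k)_{k\in J}$. Regard $\omega$ as an alternating form on $N$, and put $m_E=\omega(n,\cdot)\in M$. Then $\langle m_E,n\rangle=0$.

The residue of $\omega$ along $E$ is $d\log(z^{m_E}|_E)$. It vanishes by Lemma 5.1. So $z^{m_E}$ restricts to a constant $c_E\ne0$ on $E$.

By (b) and (2), $\sum_jn_j\beta_j^\vee=0$. Therefore
$$(m_E)_k=\sum_{j<k}\kappa_{jk}n_j-\sum_{j>k}\kappa_{jk}n_j=\kappa_{kk}n_k+2\sum_{j<k}\kappa_{jk}n_j.$$
By (a), the first nonzero coordinate of $n$ is negative. The formula shows that $m_E\ne0$ and that its first nonzero coordinate is also negative.

Take $P_E=1-c_E^{-1}z^{m_E}$. Since $\langle m_E,n_{E'}\rangle=\omega(n_E,n_{E'})$, condition (S) holds with all $\delta_{E,m}=1$. The vector with coordinates $\xi_k=-Q^{\ell-k}$ is positive for every large integer $Q$.

### 5.4. Conclusion

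The bundles $L_{\varpi_i}$ are globally generated and their tensor product is ample. So Theorem B applies, with the trivializations given by $p(z)$. For fixed $\lambda$ and large $Q$, the operation $\operatorname{in}_\xi$ selects the lexicographically largest monomial of each section of $L_\lambda$. The cone $\sigma$ does not depend on $Q$. This proves (1) and (2).

The Richardson subvarieties of codimension one in $X$ are the components of $\partial X$. One of higher codimension lies in two distinct Richardson subvarieties of dimension one greater, because a Bruhat interval of length at least two has at least two atoms and two coatoms. It is then a component of their intersection. By induction, every proper Richardson subvariety is a stratum. This proves (3).

A projected Richardson variety $\Pi\subset G/P$ is normal and is the birational image of some $X_w^v$ [KLS]. An ample line bundle on $G/P$ pulls back to $L_\lambda$ for a dominant $\lambda$, so its section ring on $\Pi$ is $\bigoplus_kH^0(X_w^v,L_{k\lambda})$. The initial algebra of this ring is the normal semigroup ring of the cone over $\Delta(\lambda)$. Its Rees algebra proves (4). ∎

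## 6. The role of the hypotheses

Neither (S) nor the existence of a positive vector can be dropped from Theorem B. Consider the quartic surface
$$X=\{x_0x_1x_2x_3=x_1^4+x_2^4+x_3^4\}\subset\mathbb P^3.$$
Its only singular point is $[1:0:0:0]$, so it is normal. The open set $x_1x_2x_3\ne0$ is a torus, and the residue generator of the canonical sheaf restricts to $\Omega$ there. Thus $X$ is a model with $D=0$.

The exchange divisors are twelve lines, with $n_E\in\{(1,0),(0,1),(-1,-1)\}$. Let $\iota$ be rotation by a right angle. The polynomials $P_E=1+z^{4\iota(n_E)}$ satisfy (S), but admit no positive vector. Reversing the exponent for the third direction gives exchange polynomials that admit a positive vector but violate (S).

Since $h^2(X,\mathcal O_X)=1$, semicontinuity rules out any flat projective degeneration of $X$ to a normal toric variety. So the normal version of [Mo, Problem 9.9] needs some hypothesis when strictly log canonical varieties are allowed.

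We do not settle that problem for Fano varieties without (S), and we do not give closed formulas for the facets of the cones in Theorem A.
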